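# Single-copy spectrum estimation needs nearly $d^3$ copies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bakshi, Singh and Tan estimate the spectrum of a $d$-dimensional quantum state to error $\varepsilon$ from $O(d^3\min\{(\varepsilon\log d)^{-2},(\varepsilon\log d)^{-4}\})$ single-copy measurements. They conjecture that no adaptive single-copy protocol does better. The best known lower bound was smaller by a factor of $d$. We prove the conjecture for $\varepsilon=O(1/\log d)$. For every $\varepsilon$ below an absolute constant, we prove it for protocols with boundedly many rounds, and up to a factor $O(\log\log d)$ for all protocols. We also prove a nearly cubic lower bound for estimating von Neumann entropy.

## 1. Introduction

A *protocol* measures $n$ copies of a state $\rho$ on $\mathbb C^d$, one at a time. Each measurement (POVM) may depend on earlier outcomes and on a random seed. The protocol has *$R$ rounds* if the copies come in $R$ batches and each POVM depends only on the seed and on earlier batches. The value $R=\infty$ means no restriction.

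A protocol *estimates the spectrum to error $\varepsilon$* if, for every $\rho$, with probability at least $2/3$ its output is within total variation distance $\varepsilon$ of the sorted eigenvalues of $\rho$. Put
$$N(d,\varepsilon)=d^3\min\{(\varepsilon\log d)^{-2},(\varepsilon\log d)^{-4}\}.$$

**Previous results.** With entangled measurements the complexity is $\Theta(N/d)$. The lower bound is due to Wang [Wan] and the upper bound to Bakshi, Singh and Tan [BST]; see also [PSTW, FOW].

With single-copy measurements, full tomography costs $\Theta(d^3/\varepsilon^2)$ [CHLLS]. Pelecanos, Tan, Tang and Wright [PTTW] showed that the spectrum is cheaper to learn. The best upper bound is $O(N)$, by a two-step algorithm of [BST], who conjecture that it is optimal among all adaptive protocols.

To my knowledge, the best lower bounds were $\Omega(N/d)$, inherited from the entangled case, and $\Omega(d^{3/2}/\varepsilon^2)$, from mixedness testing [CHLL]. Fanizza, O'Donnell and Wadhwa [FOW] also pose the problem of closing the gap.

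**Theorem 1.** *There are absolute constants $c,\varepsilon_0,d_0>0$ with the following property. For $d\ge d_0$ and $0<\varepsilon\le\varepsilon_0$, every $R$-round protocol, $1\le R\le\infty$, that estimates the spectrum to error $\varepsilon$ uses*
$$n\ \ge\ \frac{c\,N(d,\varepsilon)}{\min\{R^2,\ \log(2+\varepsilon\log d)\}}$$
*copies.*

Combining this with [BST] gives the following, for $\varepsilon\le\varepsilon_0$.

- For $\varepsilon=O(1/\log d)$, the fully adaptive complexity is $\Theta(d^3/(\varepsilon\log d)^2)$, as conjectured.
- No protocol with boundedly many rounds beats the rate $N$.
- In all cases the conjecture holds up to a factor $O(\log\log d)$.

I do not remove this last factor when both $R$ and $\varepsilon\log d$ are unbounded, and I do not know whether it can be removed.

**Theorem 2.** *Estimating the von Neumann entropy to a sufficiently small constant additive error requires $\Omega(d^3/(\log^4d\,\log\log d))$ copies with adaptive single-copy measurements.*

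Here $O(d^3)$ copies suffice, by [BST] and Fannes' inequality. With entangled measurements the complexity is subquadratic [CGW].

## 2. The idea, and tools

Li and Chen [LC] study traces of high-dimensional covariance matrices through sums over *mutually distinct* sample indices. Deleting the repeated indices removes the large bias terms, and what remains can be analysed as a martingale. Similar sums appear here in the derivatives of the likelihood instead of in an estimator.

Let $\tau=\operatorname{tr}/d$, and for Hermitian $X$ put
$$\rho(X)=\big(I+X-\tau(X)I\big)/d .$$
If the observed POVM elements are $M_1,\dots,M_n$, the likelihood is $f_X=\prod_t\operatorname{tr}(M_t\rho(X))$. Each factor is affine in $X$, so
$$\frac{\nabla^kf_X[\Delta,\dots,\Delta]}{f_X}=\sum_{t_1,\dots,t_k\ \text{distinct}}\operatorname{tr}(s_{t_1}\Delta)\cdots\operatorname{tr}(s_{t_k}\Delta).$$
The scores $s_t$ are martingale differences, however adaptive the protocol is. Take independent bounded complex variables $\xi_t$ with $\mathbb E\xi_t=1$ and $\mathbb E\xi_t^j=0$ for $j\ge2$. The distinct-index sum then equals $\mathbb E_\xi(\operatorname{tr}S\Delta)^k$, where $S=\sum_t\xi_ts_t$ is a matrix martingale. When $\rho\succeq I/(4d)$, its norm is at most about $\sqrt{n\log d/d}$.

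Section 3 turns such a representation into indistinguishability when $\|S\|\ll d/\|X\|$. This is the source of the exponent 3. To control the logarithms, the proof uses the Gaussian form of the representation, in which distinct-index sums become Wick powers.

**Notation.** Throughout, $d$ is large, $K=\lceil4\log d\rceil$ and $k=K+1$. Constants are absolute, and all $o(1)$ terms are uniform in the other parameters. The norm $\|\cdot\|$ is the operator norm.

Hermitian matrices carry the inner product $\langle A,A'\rangle=\operatorname{tr}AA'$. We write $\Gamma$ for a standard Gaussian element of this real space. Recall that $\|\Gamma\|\le3\sqrt d$ with probability $1-o(1)$.

We identify a positive semidefinite quadratic form $Q$ on this space with its operator. Call $Q$ *$(\sigma,v)$-bounded* if $\zeta\sim\mathcal N(0,Q)$ satisfies $\mathbb E\zeta^2\preceq\sigma^2I$, and $Q(\Delta)\le v^2\operatorname{tr}\Delta^2$ for all $\Delta$. This property passes to every smaller form. If $Q=\sum_t\langle V_t,\cdot\rangle^2$, then $\mathbb E\zeta^2=\sum_tV_t^2$.

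We use three published results.

**(T1)** [BBvH, Corollary 2.2, with the bound $\|X_{\rm free}\|\le2\sigma$.] If $Q$ is $(\sigma,v)$-bounded and $\zeta\sim\mathcal N(0,Q)$, then
$$\mathbb P\big(\|\zeta\|>2\sigma+C\sqrt{\sigma v}(\log d)^{3/4}+Cvt\big)\le e^{-t^2}.$$
So there is a constant $C_1$ such that $v\le\sigma/\log^2d$ implies $\mathbb P(\|\zeta\|>C_1\sigma)\le1/d$ and $\mathbb E\|\zeta\|^k\le(C_1\sigma)^k$.

**(T2)** [Tro, Lemma 2.1.] Let $Y_t$ be adapted and $W_t$ predictable Hermitian $q\times q$ matrices with $\log\mathbb E_{t-1}e^{Y_t}\preceq W_t$. Then $\mathbb E\operatorname{tr}\exp\sum_t(Y_t-W_t)\le q$.

**(T3)** [CDS.] Every POVM on $\mathbb C^d$ is a random choice of POVMs with at most $d^2$ outcomes. We therefore assume that all POVMs have at most $d^2$ elements, all nonzero.

## 3. Paths that preserve moments

Let $U$ be a Haar unitary, and write $X_U=UXU^*$. The next lemma uses the Schwinger–Dyson equations of the unitary group with a weighted norm, in the spirit of [CGM, GN].

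**Lemma 3.** *Let $X,H$ be Hermitian of norm at most 1, with $\operatorname{tr}(HX^j)=0$ for $0\le j<K$. There is a homogeneous polynomial $W(U;T)$ of degree $k$ in the entries of $T\in\mathbb C^{d\times d}$, with coefficients continuous in $U$, such that $|W(U;T)|\le(C_0\|T\|)^k$ and*
$$\mathbb E\big[\tau(H_UT)\,e^{d\operatorname{tr}TX_U}\big]=\mathbb E\big[W(U;T)\,e^{d\operatorname{tr}TX_U}\big]\quad\text{for all }T.$$
*Here $C_0=4\cdot60^2$.*

*Proof.* A *monomial of degree $j$* is a formal product $\prod_u\tau(u)$ over nonempty words $u$. Together the words contain one letter $H$, $j$ letters $T$ and $j-1$ letters $X$. We evaluate monomials at $(H_U,X_U,T)$ and write $[m]=\mathbb E[m\,e^{d\operatorname{tr}TX_U}]$.

Give a monomial the weight $\prod_u(60|u|^2)^{-1}$, where $|u|$ is the length of $u$. Give formal linear combinations the weighted $\ell^1$ norm.

Let $m=\tau(w)\Psi$ have degree $j\le K$, where $w$ is the word containing $H$. If $w$ contains no $T$, then $\tau(w)=\tau(HX^i)$ with $i<K$, so $[m]=0$. Otherwise rotate $w=w_1\cdots w_l$ cyclically so that $w_1\ne T$ and $w_l=T$.

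Let $\delta_E$ be the derivation with $\delta_EX=EX-XE$, $\delta_EH=EH-HE$ and $\delta_ET=0$. Haar invariance gives $\mathbb E\,\delta_E\phi=0$ for anti-Hermitian $E$, and hence by linearity for all $E$. Take $E=E_{ab}$, a matrix unit, and $\phi=w_{ab}\Psi e^{d\operatorname{tr}TX}$. Sum over $a,b$, using
$$\sum_{a,b}(PE_{ab}P')_{ab}=\operatorname{tr}P\operatorname{tr}P',\qquad\sum_{a,b}w_{ab}\operatorname{tr}(E_{ab}P)=\operatorname{tr}(wP).$$
After division by $d^2$ we get
$$\begin{aligned}0={}&\sum_{p:\,w_p\ne T}\Big[\big(\tau(w_{<p})\tau(w_{\ge p})-\tau(w_{\le p})\tau(w_{>p})\big)\Psi\Big]+\big[\tau(wXT-wTX)\Psi\big]\\&+\frac1{d^2}\sum_{u\text{ in }\Psi}\ \sum_{q:\,u_q\ne T}\big[\tau(wu_{\ge q}u_{<q}-wu_{>q}u_{\le q})\Psi_u\big],\end{aligned}$$
where $\Psi_u$ is $\Psi$ with the factor $\tau(u)$ removed.

The first term for $p=1$ is $[m]$. The other terms are of three kinds.

- *Splittings of $w$.* Each proper cut occurs with coefficient $0$ or $\pm1$. Relative to $m$, their total weight is at most $\sum_{p=1}^{l-1}l^2/(60p^2(l-p)^2)\le\frac8{60}\cdot\frac{\pi^2}6<\frac14$.
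- *Mergers*, on the second line. There are at most $2K$, with total relative weight at most $2K\cdot60(2K)^2/d^2<\frac14$.
- *Two monomials of degree $j+1$*, each of weight at most that of $m$.

So there are linear maps $\mathcal P$ and $\mathcal R$, independent of $T$, with $[m]=[\mathcal Pm]+[\mathcal Rm]$. The map $\mathcal P$ preserves degree and has norm at most $1/2$. The map $\mathcal R$ raises degree by one and has norm at most 2. Hence $[m]=[\mathcal R(1-\mathcal P)^{-1}m]$, and this map has norm at most 4.

Apply it $K$ times to $\tau(HT)$ to obtain $W$, of degree $k$ and norm at most $4^K$. A monomial of degree $k$ has weight at least $60^{-2k}$, because $60l^2\le60^l$. Its absolute value is at most $\|T\|^k$. The bound on $W$ follows. ∎

A *$\beta$-path* is a Lipschitz map $x:[0,1]\to[-\beta,\beta]^d$ such that $\sum_ix_i(s)^j$ is constant for $1\le j\le K$ and $\int_0^1\|x'(s)\|_\infty\,ds\le\beta d$. Given such a path, write $X_s=U\operatorname{diag}(x(s))U^*$.

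**Corollary 4.** *Let $h_X(y)$ be smooth in $X$. Suppose that for each $X$ there are a probability density $f_X$ and a random complex matrix $S$, defined jointly with $y\sim f_X$, such that for all Hermitian $\Delta$*
$$\nabla^kh_X(y)[\Delta,\dots,\Delta]=f_X(y)\,\mathbb E[(\operatorname{tr}S\Delta)^k\mid y],\qquad\mathbb E\|S\|^k\le\Big(\frac d{eC_0\beta}\Big)^k.\tag{1}$$
*Then $\int|\mathbb E_Uh_{X_1}(y)-\mathbb E_Uh_{X_0}(y)|\,dy\le1/d$ for every $\beta$-path.*

*Proof.* For almost every $s$, the matrices $X=\operatorname{diag}x(s)$ and $H=\operatorname{diag}x'(s)$ satisfy $\operatorname{tr}HX^j=0$ for $j<K$. Apply Lemma 3 to $X/\beta$, $H/\|H\|$ and $T=\beta S/d$. This gives a homogeneous polynomial $\widetilde W$ of degree $k$ with
$$|\widetilde W(U;S)|\le\frac{d^2\|H\|}\beta\Big(\frac{C_0\beta\|S\|}d\Big)^k,$$
such that
$$\mathbb E_U\,\nabla h(X_U)[H_U]=\mathbb E_U\,\big(\widetilde W(U;\nabla)h\big)(X_U)\tag{2}$$
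for every exponential $h(X)=e^{\operatorname{tr}SX}$. Here $\widetilde W(U;\nabla)$ is the constant-coefficient differential operator with symbol $\widetilde W(U;\cdot)$.

Comparing Taylor coefficients in $S$ proves (2) for polynomials $h$. Approximation in $C^k$ on a ball extends it to smooth $h$.

By (1), $\widetilde W(U;\nabla)h_X(y)=f_X(y)\,\mathbb E[\widetilde W(U;S)\mid y]$. Therefore
$$\int\Big|\frac{d}{ds}\mathbb E_Uh_{X_s}(y)\Big|\,dy\le\frac{d^2\|x'(s)\|_\infty}{\beta}\,e^{-k}.$$
Integrating in $s$ gives at most $d^3e^{-k}\le1/d$. ∎

## 4. Reduction to Gaussian observations

A *Gaussian experiment with budget $\sigma$* makes finitely many Hermitian queries $A_t$ to a hidden Hermitian matrix $Y$. It receives answers $y_t=\langle A_t,Y\rangle+g_t$, with $g_t$ independent standard normals. Queries may depend on a seed and on earlier answers, but must always satisfy $\sum_tA_t^2\preceq\sigma^2I$. Rounds are defined as before. We pad with zero queries so that batches have fixed sizes.

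**Lemma 5.** *Let $n\ge d^{5/2}$. Every $n$-copy, $R$-round protocol can be simulated by an $(R+1)$-round Gaussian experiment with $\sigma^2=C_2n/d$. For every $Y$ with $\rho(Y)\succeq I/(4d)$, the simulated output is within $o(1)$ in total variation of the protocol's output on $\rho(Y)$.*

*Proof.* Put $P=d\rho(Y)$, so that $\langle A,P\rangle=\operatorname{tr}A+\langle A-\tau(A)I,Y\rangle$. Also $(A-\tau(A)I)^2\preceq2A^2+2\tau(A^2)I$. We may thus query $P$ in place of $Y$, at the cost of a factor 4 in $\sigma^2$.

*A pilot estimate.* Query $(\sqrt n/d)E_a$, where $E_a$ runs over an orthonormal basis of the traceless Hermitian matrices. The squares of these queries sum to at most $(n/d)I$. We obtain an estimate $\widehat P$ of trace $d$.

Put $\delta=n^{-1/20}$. For fixed $M\succeq0$, the error $\operatorname{tr}M(\widehat P-P)$ is a centred Gaussian with standard deviation at most $(d/\sqrt n)\operatorname{tr}M\le\delta^2\operatorname{tr}M$. Call a POVM *good* if $|\operatorname{tr}M_i(\widehat P-P)|\le\delta\operatorname{tr}M_i$ for all its elements.

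A true run of the protocol is independent of $\widehat P$. So it uses only good POVMs, except with probability at most $2nd^2e^{-1/(2\delta^2)}=o(1)$.

*A coin.* The derivatives of orders $0,\dots,20$ of the normal density are linearly independent. Hence there is a bounded function $\phi_0$ with $\mathbb E\phi_0(u+g)=u+O(|u|^{21})$. Put $\kappa=\|\phi_0\|_\infty$ and $\phi=\phi_0/\kappa$. Then $|\phi|\le1$ and $\mathbb E\phi(\kappa u+g)=u+O(|u|^{21})$.

*Simulating a POVM $(M_i)$.* If $\operatorname{tr}M_i\widehat P<\frac18\operatorname{tr}M_i$ for some $i$, query zero and return any outcome. This never happens for a good POVM. Otherwise set
$$q_i=\frac{\operatorname{tr}M_i\widehat P}d,\qquad N_i=\frac{M_i}{\operatorname{tr}M_i\widehat P},\qquad u_i=\operatorname{tr}(N_iP)-1.$$
Draw $i,j$ independently from $q$, and query $A=\kappa(N_i-N_j)$. The answer is $y=\kappa(u_i-u_j)+g$. Return $i$ with probability $(1+\phi(y))/2$, and $j$ otherwise.

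Note that $\sum_jq_ju_j=0$. If $\mathbb E\phi(y)$ were exactly $u_i-u_j$, outcome $i$ would have probability
$$q_i\sum_jq_j(1+u_i-u_j)=q_i(1+u_i)=\operatorname{tr}M_i\rho(Y).$$
For a good POVM we have $|u_i|\le8\delta$, so the actual error is $O(\delta^{21})$. Conditionally on $\widehat P$, couple the true and simulated runs step by step. They differ with probability $o(1)+O(n\delta^{21})=o(1)$.

*The budget.* We have $0\preceq N_i\preceq8I$ and $\sum_iq_iN_i^2\preceq(8/d)I$. So $A_t^2\preceq64\kappa^2I$ and $\mathbb E_{t-1}A_t^2\preceq(32\kappa^2/d)I$. Apply (T2) to $A_t^2/(64\kappa^2)$, using $e^x\le1+2x$ on $[0,1]$. This gives
$$\mathbb P\Big(\Big\|\sum_tA_t^2\Big\|>128\kappa^2n/d\Big)\le de^{-n/d}=o(1).$$
Replace by zero any query that would exceed this bound. The queries in each batch depend only on the seed and on earlier batches. ∎

## 5. The score

Fix a Gaussian experiment with budget $\sigma$, and fix $\eta>0$. Let $f_X(y)$ be the density of the transcript $y$, consisting of the seed and the answers, when $Y=X+\eta\Gamma$.

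**Lemma 6.** *There are a $(\sigma,1/\eta)$-bounded form $Q=Q(y)$ and a Hermitian matrix $Z=Z(X,y)$, the score, such that*
$$f_{X+\Delta}(y)=f_X(y)\,e^{\langle Z,\Delta\rangle-Q(\Delta)/2},\qquad Z(X+\Delta,y)=Z-Q\Delta.\tag{3}$$
*Moreover $Z=\sum_te_tV_t$ and $Q=\sum_t\langle V_t,\cdot\rangle^2$. Under $f_X$, the $e_t$ are independent standard normals, independent of the seed. Each $V_t$ is determined by the seed and the $e$'s of earlier batches.*

*Proof.* A fixed transcript fixes the map $\mathcal A\Delta=(\langle A_t,\Delta\rangle)_t$. Integrating out $\Gamma$ shows that $f_X(y)$ is the $\mathcal N(\mathcal AX,\,I+\eta^2\mathcal A\mathcal A^*)$ density evaluated at the answers.

Let $\Lambda\Lambda^{\mathsf T}$ be the Cholesky factorization of this covariance. Put
$$e=\Lambda^{-1}(y-\mathcal AX),\qquad V_t=\sum_r(\Lambda^{-1})_{tr}A_r.$$
This gives (3).

Row $t$ of $\Lambda^{-1}$ depends only on $A_1,\dots,A_t$. So for a fixed seed, $y\mapsto e$ is a triangular bijection, and $e_t$ is affine in $y_t$ with slope $1/\Lambda_{tt}$. Since $f_X(y)=\prod_t(2\pi)^{-1/2}\Lambda_{tt}^{-1}\exp(-e_t^2/2)$, the $e_t$ are independent standard normals.

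Finally, $Q=\mathcal A^*\mathcal A(1+\eta^2\mathcal A^*\mathcal A)^{-1}$. This is at most $\mathcal A^*\mathcal A$ and at most $\eta^{-2}$. ∎

The next criterion needs a bound on the score at only one end of a path.

**Proposition 7.** *Suppose $1/\eta\le\sigma/\log^2d$ and $C_1\sigma\le\theta\le d/(6eC_0\beta)$. Let $x(s)$ be a $\beta$-path. Let $p$ be the probability that $\|Z(X_0,y)\|>\theta$, where $U$ is Haar and $y\sim f_{X_0}$. Then*
$$d_{\rm TV}(\mathbb E_Uf_{X_0},\ \mathbb E_Uf_{X_1})\le p+2/d.$$

*Proof.* Given $y$, let $\zeta,\zeta'$ be independent with law $\mathcal N(0,Q)$. Define
$$h_X(y)=f_X(y)\,\mathbb P_\zeta\big(\|Z(X,y)+\zeta\|\le2\theta\big).$$
Use (3) and the Gaussian shift formula $\mathbb EF(\zeta-Q\Delta)=\mathbb E[F(\zeta)e^{-\langle\zeta,\Delta\rangle-Q(\Delta)/2}]$. With $\chi=\mathbf 1\{\|Z+\zeta\|\le2\theta\}$, they give
$$h_{X+\Delta}=f_X\,\mathbb E_\zeta\big[\chi\,e^{\langle Z-\zeta,\Delta\rangle-Q(\Delta)}\big]=f_X\,\mathbb E_{\zeta,\zeta'}\big[\chi\,e^{\operatorname{tr}((Z-\zeta+i\sqrt2\zeta')\Delta)}\big].$$
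So $h$ is smooth in $X$, and the identity in (1) holds with $S=\chi\,(Z-\zeta+i\sqrt2\zeta')$.

We have $\|S\|\le2\theta+2\|\zeta\|+\sqrt2\|\zeta'\|$. By (T1), applied conditionally on $y$, $\mathbb E\|S\|^k\le(6\theta)^k$. Corollary 4 now gives $\|\mathbb E_Uh_{X_1}-\mathbb E_Uh_{X_0}\|_1\le1/d$.

Finally $0\le h\le f$, and $\int\mathbb E_Uh_{X_0}\ge1-p-1/d$ by (T1). Hence $\int\mathbb E_Uh_{X_1}\ge1-p-2/d$. The triangle inequality completes the proof. ∎

The usual matrix martingale inequality gives $\|Z\|\lesssim\sigma\sqrt{\log d}$. Passing to a symmetric tensor power reduces the logarithm.

**Lemma 8.** *Let $Z=\sum_te_tV_t$, with $e_t$ independent standard normals and $V_t$ predictable Hermitian matrices. Suppose $\sum_t\langle V_t,\cdot\rangle^2$ is always $(\sigma,v)$-bounded. For each integer $1\le m\le d$, with probability at least $1-2e^{-m}$,*
$$\|Z\|\le\sqrt{2(\sigma^2+mv^2)\log(2e^2d/m)}.$$

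*Proof.* Let $\widetilde V=\sum_{i=1}^mI^{\otimes(i-1)}\otimes V\otimes I^{\otimes(m-i)}$, restricted to $\operatorname{Sym}^m\mathbb C^d$. This space has dimension $\binom{d+m-1}m\le(2ed/m)^m$.

Fix $\lambda>0$. By (T2) and Markov's inequality, with probability at least $1-e^{-m}$,
$$\lambda\widetilde Z-\frac{\lambda^2}2\sum_t\widetilde V_t^2\ \preceq\ m\log(2e^2d/m)\,I.$$
Evaluate this on $u^{\otimes m}$, for a unit vector $u$. The matrix $\widetilde Z$ gives $m\,u^*Zu$. The matrix $\widetilde V_t^2$ gives $m\,u^*V_t^2u+m(m-1)(u^*V_tu)^2$. Thus, for all unit $u$ at once,
$$u^*Zu\le\frac\lambda2(\sigma^2+mv^2)+\frac1\lambda\log(2e^2d/m).$$
Choose the best $\lambda$, and repeat the argument for $-Z$. ∎

## 6. The hard spectra

Moment matching is the standard source of hard instances for such problems [HJW, FOW, Wan]. We need a whole path with matched moments, starting at the spectrum of a matrix that has a large Gaussian part.

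Fix $0<b\le1/12$ and an integer $1\le D\le K$, and put $B=bD^2$. Write a point of $[0,B]$ as $B\sin^2(\varphi/2)$, and call $\varphi\in[0,\pi]$ its *angle*. Divide $[0,\pi]$ into $L=K^{13}$ equal *cells*. Put
$$\omega(\varphi)=D^2\sin\varphi\,(1+D\varphi)^{-6}.$$

Let $\varrho$ be the probability density proportional to $(4+a)^{-3}$ on $[-3,D^2+3]$. Let $A$ be the diagonal matrix of its $i/d$-quantiles, $1\le i\le d$. With $U_0$ Haar and $\Gamma_0$ an independent standard Gaussian, define
$$X_*=b\,\big(U_0AU_0^*+\Gamma_0/\sqrt d\big).$$
The law of $X_*$ is unitarily invariant.

**Lemma 9.** *With probability $1-o(1)$, the eigenvalue vector $x$ of $X_*$ satisfies:*

1. *$x\in[-6b,7B]^d$ and $\sum_ix_i\le0$;*
2. *each cell $\mathcal I$ contains the angles of at least $cd\int_{\mathcal I}\omega$ coordinates.*

*Proof.* The first claim follows from $\|\Gamma_0\|\le3\sqrt d$, from $\tau(\Gamma_0/\sqrt d)\to0$, and from the fact that $\varrho$ has mean at most $-2$.

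For the second claim we use Pastur's equation [Pas] with an explicit error. Let $z=t+i\delta$ with $t\in[0,D^2]$ and $\delta=d^{-1/6}$. Put $G=(A+\Gamma_0/\sqrt d-z)^{-1}$ and $g=\mathbb E\tau(G)$.

The Gaussian Poincaré inequality gives $\operatorname{Var}\tau(G)\le(d\delta^2)^{-2}$. Gaussian integration by parts gives
$$(A-z-g)\,\mathbb EG=I+\mathbb E[(\tau(G)-g)G].$$
Let $g_\varrho(z)=\int\varrho(a)(a-z)^{-1}da$. Since $\operatorname{Im}(z+g)\ge\delta$, we obtain
$$|g-g_\varrho(z+g)|\le\frac1{d\delta^4}+\frac\pi{d\delta}\le2\delta^2,$$
where the second term accounts for the quantile approximation. By Cauchy–Schwarz,
$$|g_\varrho(z+g)|^2\le\frac{\operatorname{Im}g_\varrho(z+g)}{\operatorname{Im}(z+g)}\le\frac{\operatorname{Im}g+2\delta^2}{\operatorname{Im}g+\delta}\le1.$$
Hence $|z+g-t|\le2$. The Poisson kernel at $z+g$ therefore gives mass at least $1/4$ to $[t-3,t+3]$. On that interval $\varrho\ge c(1+t)^{-3}$. It follows that $\operatorname{Im}g\ge c'(1+t)^{-3}$.

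Let $J$ be the image of a cell $\mathcal I$ under $\varphi\mapsto D^2\sin^2(\varphi/2)$, so that $L^{-2}\le|J|\le1$. Let $J'$ be its middle half. The fraction of eigenvalues of $X_*/b$ in $J$ is at least
$$\frac1\pi\int_{J'}\operatorname{Im}\tau(G)\,dt-C\delta L^2.$$
The integral has standard deviation at most $d^{-2/3}$. Its mean is at least $c\int_J(1+t)^{-3}dt\ge\frac c2\int_{\mathcal I}\omega\ge K^{-C}$. Apply Chebyshev's inequality and a union bound over the cells. ∎

Next define
$$\psi(\varphi)=c_D\,D^3\sin^2\varphi\,\Big(\frac{\sin(D\varphi/2)}{D\sin(\varphi/2)}\Big)^8,$$
normalized to have mean 1 on the circle. This is an even trigonometric polynomial of degree less than $4D$. The bracket is at least $c$ on $[0,1/D]$, and at most $C/(1+D\varphi)$ in absolute value on $[0,\pi]$. Hence $c_D\asymp1$, and $\psi\le C\omega\le CD$ on $[0,\pi]$.

Put $M=5K$. Let $\mu$ and $\nu$ be the images under $\varphi\mapsto B\sin^2(\varphi/2)$ of
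$$\psi(\varphi)\frac{d\varphi}{2\pi}\qquad\text{and}\qquad\frac1M\sum_{j=0}^{M-1}\psi(2\pi j/M)\,\delta_{2\pi j/M}.$$
The $M$-point rule is exact for trigonometric polynomials of degree less than $M$. So $\mu$ and $\nu$ are probability measures with the same first $K$ moments.

**Lemma 10.** *The Wasserstein distance satisfies $W_1(\mu,\nu)\ge c\,bD/K$.*

*Proof.* Let $\varphi,\varphi'\in[0,\pi]$ with $\varphi'\in(2\pi/M)\mathbb Z$. The corresponding points are at distance
$$B\sin\frac{\varphi+\varphi'}2\,\Big|\sin\frac{\varphi-\varphi'}2\Big|\ \ge\ \frac B{2\pi}\sin\varphi\,|\varphi-\varphi'|\ \ge\ \frac B{2\pi M}\sin\varphi\,(1-\cos M\varphi).$$
The function $\psi(\varphi)(1-\cos M\varphi)/\pi$ is a probability density on $[0,\pi]$, bounded by $CD$. Under it, $\sin\varphi$ has mean at least $c/D$. So the mean distance from a sample of $\mu$ to the support of $\nu$ is at least $cB/(MD)$. ∎

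**Lemma 11.** *There is an absolute constant $\alpha>0$ with the following property. Every $x$ as in Lemma 9 is the start of a $7B$-path that moves coordinates only within $[0,B]$. Its endpoint $\tilde x$ satisfies, for every Lipschitz function $F$,*
$$\frac1d\sum_i\big(F(\tilde x_i)-F(x_i)\big)=\alpha\int F\,d(\nu-\mu)+O(BK^{-11}\operatorname{Lip}F).\tag{4}$$

*Proof.* We work with angles, and regard $\mu,\nu$ as measures on angles. The first $K$ power sums are preserved exactly when $\sum_i\cos l\varphi_i$ is preserved for $1\le l\le K$, the sum being over the coordinates that move.

*The main motion.* Select $\lfloor\alpha d\mu(\mathcal I)\rfloor$ coordinates from each cell $\mathcal I$. Since $\psi\le C\omega$, a small constant $\alpha\le1/2$ leaves at least half of each cell unselected.

Assign the selected coordinates targets in the support of $\nu$. Do this so that each atom receives $\alpha d$ times its mass, up to an error $O(L)$. For any 1-Lipschitz function $g$ of the angle, moving all of them to their targets changes $\sum_ig(\varphi_i)$ by
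$$\alpha d\int g\,d(\nu-\mu)+O(d/L).\tag{5}$$
For $g=\cos(l\varphi)/l$ with $1\le l\le K$, the integral vanishes.

Move these coordinates monotonically, one at a time. Let $e_l(s)$ be the accumulated change in $\sum_i\cos(l\varphi_i)/l$. By Hoeffding's inequality for sampling without replacement and a union bound, some order keeps every partial sum within $O(\sqrt{d\log d})$ of its proportional share of the total. In this order, $|e_l(s)|\le CdK^{-13}$ for all $l$ and $s$.

*The correction.* Put $r=\lfloor dK^{-9}\rfloor$ and $\vartheta_j=\pi j/(K+1)$ for $1\le j\le K$. Within distance $K^{-3}$ of $\vartheta_j$ we have $\omega\ge cK^{-5}$. So at least $cdK^{-8}$ unselected angles lie there. Choose a set $\mathcal C_j$ of $r$ of them.

For $\lambda\in\mathbb R^K$ define
$$\Phi_l(\lambda)=\frac1{lr}\sum_{j=1}^K\sum_{i\in\mathcal C_j}\big(\cos l\varphi_i-\cos l(\varphi_i+\lambda_j)\big),\qquad1\le l\le K.$$
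On the ball $\|\lambda\|_2\le K^{-3}$, the Jacobian of $\Phi$ is within $2/K$ in operator norm of the matrix $(\sin l\vartheta_j)_{l,j}$. All singular values of that matrix equal $\sqrt{(K+1)/2}$. By the contraction principle, $\Phi$ has a 2-Lipschitz right inverse on the ball of radius $K^{-3}/2$, sending 0 to 0.

Since $\|e(s)/r\|_2\le CK^{-7/2}$, we can solve $\Phi(\lambda(s))=e(s)/r$. Shift the angles in $\mathcal C_j$ by $\lambda_j(s)$. This cancels $e(s)$ exactly.

The main motion has length at most $Bd/2$, and the correction has length $O(Bd\sqrt K/r)$. So we have a $7B$-path. The correction moves $Kr$ coordinates by at most $BK^{-3}$ each. Together with (5), this gives (4). ∎

## 7. Proofs of the theorems

**Proposition 12.** *Let $b,D,B$ be as above. Put $\ell=\min\{R^2,\log3D\}$ and $\eta=B/(K^3\sqrt d)$. Consider any $R$-round protocol with $n\le c\,d^3/(B^2\ell)$ copies. There are $x,\tilde x$ as in Lemmas 9 and 11 such that the protocol's output laws on*
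$$\rho\big(U\operatorname{diag}(x)U^*+\eta\Gamma\big)\quad\text{and}\quad\rho\big(U\operatorname{diag}(\tilde x)U^*+\eta\Gamma\big)$$
*are at total variation distance $o(1)$. Here $U$ is Haar, and $\Gamma$ is conditioned on $\|\Gamma\|\le3\sqrt d$.*

*Proof.* Both vectors have entries at least $-1/2$ and nonpositive sum. The noise changes $d\rho$ by at most $6BK^{-3}=o(1)$ in norm. So both states are at least $I/(4d)$.

Put $\gamma=\gamma_0/\sqrt\ell$ and $\sigma=\gamma d/B$, where $\gamma_0$ is a small constant. Pad the protocol to $n=\lfloor\sigma^2d/C_2\rfloor$ copies; this exceeds $d^{5/2}$. By Lemma 5 it suffices to treat a Gaussian experiment with budget $\sigma$ and $R+1$ rounds. There we may drop the conditioning on $\Gamma$, at cost $o(1)$. Note that both $1/\eta$ and $\sqrt d/b$ are at most $\sigma/\log^2d$.

We bound the score $Z=Z(X_*,y)$ for $y\sim f_{X_*}$. Condition on $U_0$, and put $\bar Z=\mathbb E[Z\mid y,U_0]$.

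*The fluctuation $Z-\bar Z$.* By (3), the posterior law of $X_*$ is Gaussian with covariance $(Q+d/b^2)^{-1}$. So $Z-\bar Z$ is conditionally a centred Gaussian with covariance $Q(Q+d/b^2)^{-1}Q\preceq Q$. By (T1), $\|Z-\bar Z\|\le C_1\sigma$ with probability at least $1-1/d$.

*The mean $\bar Z$.* Differentiation under the integral shows that $\bar Z$ is itself a score. It is the score at the centre $bU_0AU_0^*$ when the noise variance $\eta^2$ is replaced by $\eta^2+b^2/d$. By Lemma 6 it is a Gaussian martingale whose form is $(\sigma,\sqrt d/b)$-bounded. We bound it in two ways.

- Apply Lemma 8 with $m=\lceil\gamma^2d/D^4\rceil$. Then $m\to\infty$ and $md/b^2\le2\sigma^2$. So $\|\bar Z\|\le C\sigma\sqrt{\log(3D/\gamma)}$ with probability $1-o(1)$.
- Suppose $\ell=R^2$. The contribution of each batch is Gaussian given the earlier batches. By (T1), $\|\bar Z\|\le C_1(R+1)\sigma$ with probability at least $1-(R+1)/d=1-o(1)$.

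Use the first bound when $\ell=\log3D$ and the second otherwise. In both cases, with probability $1-o(1)$,
$$\|Z\|\le\theta:=C\gamma_0\sqrt{\log(e/\gamma_0)}\;\frac dB.$$
We may take $C\ge C_1$, so that $\theta\ge C_1\sigma$. Fix $\gamma_0$ so small that $\theta\le d/(42eC_0B)$.

Given its eigenvalues $x$, the matrix $X_*$ has the law of $U\operatorname{diag}(x)U^*$. By Markov's inequality, some $x$ satisfies the conclusions of Lemma 9 and also $\mathbb P(\|Z\|>\theta\mid x)=o(1)$. Apply Proposition 7, with $\beta=7B$, to the path from Lemma 11. ∎

**Proof of Theorem 1.** By (4), Lemma 10 and Kantorovich duality, the sorted spectra of $\rho(\operatorname{diag}x)$ and $\rho(\operatorname{diag}\tilde x)$ are at total variation distance at least $c_1bD/K$, for an absolute constant $c_1$. By Weyl's inequality, the noise moves each spectrum by at most $3BK^{-3}=o(bD/K)$.

Suppose $\varepsilon\le c_1bD/(3K)$. Then an estimator with error $\varepsilon$ distinguishes the two random states with probability at least $2/3$ under each. By Proposition 12 it needs more than $cd^3/(B^2\ell)$ copies.

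It remains to choose $b$ and $D$. Put $u=3\varepsilon K/c_1$.

- If $u\le1/12$, take $b=u$ and $D=1$.
- Otherwise take $b=1/12$ and $D=\lceil12u\rceil$. Then $D\le K$ provided $\varepsilon\le\varepsilon_0:=c_1/36$.

In both cases $bD\ge u$ and $B\asymp\max\{u,u^2\}$. Thus $d^3/B^2\asymp N(d,\varepsilon)$. Also $\log3D\asymp\log(2+\varepsilon\log d)$. ∎

**Proof of Theorem 2.** Take $b=1/12$ and $D=K$, so that $B^2\ell\asymp\log^4d\,\log\log d$. By Proposition 12, it suffices to show that the two entropies differ by a constant.

Let $a=1-\frac1d\sum_ix_i\in[1,3/2]$ and $F(x)=(x+a)\log(x+a)$. The entropy of $\rho(\operatorname{diag}x)$ is $\log d-\frac1d\sum_iF(x_i)$, and the same formula holds for $\tilde x$. On the relevant range $F$ is $O(\log K)$-Lipschitz. By (4), the two entropies differ by $\alpha|\int F\,d(\nu-\mu)|+o(1)$, with the noise included.

We have
$$u\log u=\int_0^\infty\Big(\frac u{1+t}-1+\frac t{u+t}\Big)dt,$$
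and $\nu-\mu$ annihilates affine functions. Hence
$$\int F\,d(\nu-\mu)=\int_0^\infty t\,\mathcal G(a+t)\,dt,\qquad\mathcal G(z)=\int\frac{d(\nu-\mu)(x)}{x+z}.$$
Define $s>0$ by $\cosh s=1+2z/B$. At $x=B\sin^2(\varphi/2)$,
$$\frac1{x+z}=\frac2{B\sinh s}\sum_{l\in\mathbb Z}e^{-|l|s}e^{il\varphi}.$$
The error of the $M$-point rule is the sum of the integrand's Fourier coefficients at the nonzero multiples of $M$. Since $\deg\psi<M$, this gives
$$\mathcal G(z)=\frac{4\,\psi(is)}{B\sinh s\,(e^{Ms}-1)}.$$
From the definition of $\psi$, we have $\psi(is)\le-cK^3\sinh^2s$. So $\mathcal G(z)<0$ for all $z>0$. For $z\in[2,4]$ we have $s\asymp1/K$, and therefore $\mathcal G(z)\le-c$. It follows that $\int F\,d(\nu-\mu)\le-c$. ∎
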